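\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Widim}{Widim}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Mean dimension for generic $J$]
{Mean dimension of $J$-holomorphic Brody curves for generic $J$}
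\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for a generic tame (or compatible) almost complex structure $J$ on a closed symplectic manifold with $c_1=\lambda[\omega]$, $\lambda\le0$, the space of $J$-holomorphic Brody curves has positive mean dimension if and only if there is a $J$-holomorphic sphere. This extends a conjecture of Gromov, recently proved for projective manifolds, to generic almost complex structures. We deduce it from a Sard--Smale type theorem for entire curves in an arbitrary closed symplectic manifold: for generic $J$ without spheres, the mean dimension is at most the largest index per unit area.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n\ge4$. We write $\CJ_\omega$ for the space of smooth tame almost complex structures with the $C^\infty$ topology. All statements and proofs below hold equally for compatible ones. For generic $J$, the simple closed curves of genus $g$ in a class $\beta$ form a manifold of dimension
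\begin{equation}\label{eq:index}
2\big(c_1(\beta)+(n-3)(1-g)\big),
\end{equation}
see \cite{G1}, \cite{M}, \cite{MS}. The proof needs a Fredholm operator and a piece of the curve which the rest of the curve avoids. A curve parametrized by the whole plane need not provide either.

Gromov \cite{G2} introduced the notion of dimension appropriate to such curves. Fix a Riemannian metric on $M$, and let $\CL$ be the compact space of $1$-Lipschitz maps $\C\to M$. Its $J$-holomorphic elements are the \emph{Brody curves}, and they form a closed translation invariant subset $\CB(J)$. Put $Q_R=[0,R]^2$ and $d_R(f,f')=\max_{Q_R}d(f,f')$. Let $\Widim_\e(\CB(J),d_R)$ be the least $m$ such that $\CB(J)$ has a finite open cover of multiplicity at most $m+1$ by sets of $d_R$-diameter less than $\e$. The \emph{mean dimension} is
$$
\mdim\CB(J)=\sup_{\e>0}\ \inf_{R\in\N}\ R^{-2}\Widim_\e(\CB(J),d_R).
$$

A rational curve makes this number positive. Gromov conjectured the converse for projective manifolds \cite[0.6.3]{G2}, and this was recently proved by Liu, Wang and Wu \cite{LWW}. Their proof goes through Zariski closures and algebraic foliations, which a general $J$ does not possess. The converse fails for compact Hermitian manifolds, by an example of Tsukamoto \cite{T1}. Our first result is the following.

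\begin{thm}\label{thm:gromov}
Suppose $c_1(M,\omega)=\lambda[\omega]$ with $\lambda\le0$. Then for all $J$ in a residual subset of $\CJ_\omega$, we have $\mdim\CB(J)>0$ if and only if there is a nonconstant $J$-holomorphic sphere.
\end{thm}

This is a special case of a theorem valid for every $(M,\omega)$. Let $\sigma$ be a closed form representing $c_1$, and set
$$
\gamma(J)=\lim_{R\to\infty}R^{-2}\max_{f\in\CB(J)}\int_{Q_R}f^*\sigma .
$$
The limit exists by subadditivity and is independent of $\sigma$ by Stokes' theorem. It is nonnegative because constant maps are allowed. In view of \eqref{eq:index} with $g=1$, the number $2\gamma(J)$ is the largest index per unit area.

\begin{thm}\label{thm:main}
Let $(M,\omega)$ be any closed symplectic manifold of dimension at least four. There is a residual subset $\CJ_\omega^{md}\subset\CJ_\omega$ such that every $J\in\CJ_\omega^{md}$ either admits a nonconstant $J$-holomorphic sphere or satisfies
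$$
\mdim\CB(J)\le2\gamma(J).
$$
\end{thm}

\begin{cor}\label{cor:zero}
Suppose $c_1=\lambda[\omega]$ with $\lambda\le0$, and $c_1(\beta)<3-n$ for all spherical classes with $\omega(\beta)>0$. Then $\mdim\CB(J)=0$ for generic $J$. This applies to linear symplectic tori, to K3 surfaces, and to smooth hypersurfaces of degree at least $2n$ in $\C P^{n+1}$.
\end{cor}

On such a torus every tame $J$ has nonconstant Brody curves, by Bangert's theorem \cite{B}. For the standard $\C P^n$ the equality $\mdim=2\gamma$ is a theorem of Tsukamoto \cite{T2}, whose lower bound is due to Matsuo and Tsukamoto \cite{MT}. Upper bounds for other projective manifolds are in \cite{LWW}, and pseudo-holomorphic cylinders were studied by Gournay \cite{Go}. We know of no earlier bound by the index for non-integrable $J$. We do not bound the mean dimension when spheres are present, and we do not decide whether Brody curves disappear altogether when $\lambda<0$ in Corollary \ref{cor:zero}.

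The paper is organized as follows.

Section \ref{sec:count} contains the main argument. We perturb $J$ at random and count the images of Brody curves on a large square at an exponentially fine resolution. Bounding mean dimension by such a count and Riemann--Roch is the method of \cite{T2}. Replacing Sard's theorem by a union bound over approximate solutions, sorted by how closely they recur, goes back to Kaloshin and Hunt \cite{KH} for periodic orbits. The cokernel is killed by the unique continuation argument of \cite{M}. There are two further difficulties. Distant parts of a curve may have almost the same image, and then they cannot be perturbed independently. Moreover, near a critical point the image does not control the parametrization linearly. We meet the first by discarding repeated sheets and the second by reparametrizing outside small discs.

In section \ref{sec:select} we prove the lemma that discards repeated sheets. In section \ref{sec:width} we pass from the count of images to widths and prove Theorem \ref{thm:main}. Section \ref{sec:cor} derives Theorem \ref{thm:gromov} and Corollary \ref{cor:zero}. The appendix describes typical curves for invariant measures, and is the only place where the absence of spheres is used directly.

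\section{Transversality at exponentially small scales}\label{sec:count}

\subsection{Setting}

Fix $J_0\in\CJ_\omega$ without nonconstant spheres and an integer $k\ge10$. We consider structures $J$ of class $C^k$ which are $C^k$-close to $J_0$. The curves in $\CB(J)$ are then uniformly bounded in $C^k$, so convergence in $\CL$ implies convergence in $C^{k-1}_{loc}$. Constants $C,c>0$ depend only on these data.

We write $z=x+iy$ and $f_z=f(z+\cdot)$. The disc of radius $r$ about $z$ is $D_r(z)$, and $jA$ is the concentric $j$-fold dilate of a square $A$. To $f\in\CL$ we attach the probability measure $\mu_{f,R}=R^{-2}\int_{Q_R}\delta_{f_z}\,dx\,dy$ on $\CL$. If $f\in\CB(J)$, $J\to J_0$ and $R\to\infty$, every limit of these measures is a translation invariant measure on $\CB(J_0)$.

Given $R,S,\kappa_*$, we call two curves \emph{$\e$-close} if, in either order $f,f'$,
\begin{itemize}
\item $d(f,f')\le1/S$ on $2Q_R$, and
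\item $\dist\big(f(z),f'(D_{1/S}(z))\big)\le\e$ whenever $z\in Q_R$ and $|df(z)|\ge\kappa_*$.
\end{itemize}
Thus only the images are compared at the scale $\e$. The goal of this section is the following count.

\begin{thm}\label{thm:count}
Let $a>2\gamma(J_0)$, $\kappa_*>0$ and $\Lambda\in\N$. For every large $S$ there are a structure $J$, a multiple $R\ge S$ of $\Lambda$, numbers $\e_i\le1/S$ and sets $\CF_i\subset\CB(J)$ with $\#\CF_i\le\e_i^{-aR^2}$, such that every $f\in\CB(J)$ is $\e_i$-close to an element of $\CF_i$ for some $i$. The number of indices $i$ is independent of $S$, and $J\to J_0$ in $C^k$ as $S\to\infty$.
\end{thm}

The next lemma is proved in the appendix.

\begin{lem}\label{lem:typical}
There is a translation invariant set of nonconstant curves in $\CB(J_0)$, called \emph{primitive}, with the following properties.
\begin{enumerate}
\item If $g$ is primitive, $f\in\CB(J_0)$, and $f=g\circ\phi$ on a disc for a nonconstant holomorphic $\phi$, then $\phi$ is affine and $f=g\circ\phi$ on $\C$.
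\item For every invariant probability measure $\mu$ on $\CB(J_0)$, almost every curve is constant or primitive.
\item For such $\mu$ and any $\eta>0$, the measure of the set of nonconstant curves violating
\begin{equation}\label{eq:log}
\int_{D_{10\ell}(0)}\big|\log|df|\big|\le\eta\ell^4
\end{equation}
tends to $0$ as $\ell\to\infty$.
\end{enumerate}
\end{lem}

We now quantify the repetition of sheets. Given $\kappa>0$, choose $\varrho'\ll\varrho\ll\kappa$ so that, whenever $|df(z)|\ge\kappa/2$, the restriction of $f$ to $D_{2\varrho}(z)$ is an embedding $C^1$-close to its linear part. The \emph{plaque} $P(z)=P_f(z)$ is the nearly flat disc cut out of $f(D_\varrho(z))$ by the closed ball of radius $\varrho'$ about $f(z)$. For two such points set
$$
\sep(z,z')=d(f(z),f(z'))+d_{\mathrm{Hausdorff}}(P(z),P(z')).
$$
This satisfies the triangle inequality.

\begin{lem}\label{lem:prop}
Suppose $d(f(z),f(z'))\le e^{-s}$, and the points of $P(z)$ within $e^{-s}$ of $P(z')$ have area at least $\alpha$. Then
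$$
\sep(z,z')\le C_\kappa\exp\big(-c_\kappa s/\log(2+1/\alpha)\big).
$$
\end{lem}

\begin{proof}
On the ball of radius $10\varrho'$ about $f(z')$ choose coordinates $(w,w')\in\C\times\C^{n-1}$ in which the sheet through $z'$ is $\{w'=0\}$ and $J$ is standard along it. Along the sheet through $z$ we have $|\bar\del(w'\circ f)|\le C_\kappa|w'\circ f|$. By the similarity principle \cite[\S2.3]{MS}, on discs of a fixed size $|w'\circ f|$ is comparable to the norm of a bounded holomorphic function $F$.

Cartan's estimate says that if $|F|\le1$ on a disc and $\sup|F|=e^{-m}$ on the concentric half disc, then $\{|F|\le e^{-\lambda(m+1)}\}$ has relative area at most $Ce^{-c\lambda}$ in the half disc. Applying this along a bounded chain of discs gives the stated bound for $|w'\circ f|$ on a plaque of twice the radius. That plaque is then a graph over $\{w'=0\}$, and the lemma follows.
\end{proof}

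We postpone the proof of the next lemma to section \ref{sec:select}.

\begin{lem}\label{lem:select}
Let $\mu$ be an invariant probability measure on $\CB(J_0)$, and let $\kappa,\eta'>0$ and $L\in\N$. There are $m\in\N$, a multiple $L^*$ of $L$ and a neighborhood $\CU$ of $\mu$ with the following property. Let $J$ be close to $J_0$, $S$ large, $R$ a multiple of $L^*$, and $f\in\CB(J)$ with $\mu_{f,R}\in\CU$. Then for some $s=S^{6^i}$, $0\le i<m$, there are unions $E\subset\Omega\subset Q_R$ of squares of the $L$-grid, with $E$ of area at most $\eta'R^2$, such that:
\begin{itemize}
\item[(a)] every $z\in Q_R$ with $|df(z)|\ge\kappa$ has a \emph{partner} $z'\in\Omega$ with $|df(z')|\ge\kappa/2$ and $\sep(z,z')\le2e^{-s^6}$;
\item[(b)] if $z,z'\in\Omega\setminus E$, $|z-z'|\ge\varrho$ and $|df|\ge\kappa/2$ at both points, then $\sep(z,z')>e^{-s^2}$.
\end{itemize}
\end{lem}

\subsection{Linear estimates}\label{ss:linear}

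Let $D=D_f$ be the linearization of $\del_xf+J\del_yf$ at $f\in\CB(J)$. In terms of a Hermitian connection it is $\nabla_x+J\nabla_y$ plus a term of order zero bounded by $C|df|$. For complex functions $u$ we have
\begin{equation}\label{eq:tangent}
D(u\,\del_xf)=(\del_xu+i\del_yu)\,\del_xf .
\end{equation}
Hence $D$ induces a Cauchy--Riemann operator on the normal bundle of the immersed part. It also follows that $\del_xf$ is holomorphic for the complex linear part of $D$, as in \cite{IS}. This holomorphic structure has bounded curvature, so its holomorphic sections satisfy
\begin{equation}\label{eq:subh}
\Delta\log|\xi|\ge-C .
\end{equation}
Where $df\ne0$ we write the orthogonal decomposition as $\xi=\pi(\xi)\,\del_xf+\xi^\perp$.

Fix $\eta\in(0,1)$ and an invariant probability measure $\mu$. By Lemma \ref{lem:typical}(3) we can choose an integer $\ell\ge100/\eta$, then $\rho>0$, then $\kappa_0>0$, and a compact set $\CK_0\subset\CB(J_0)$ of nonconstant curves, so that the following hold.
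\begin{itemize}
\item $\CK_0$ and the constants together have measure greater than $1-\eta$.
\item Every $f\in\CK_0$ satisfies \eqref{eq:log}. Its critical points in $D_{11\ell}(0)$ number at most $1/(2\rho)$ and are $100\rho$ apart. At points of $D_{10\ell}(0)$ at distance at least $\rho/10$ from them, $|df|\ge2\kappa_0$.
\item $\kappa_0\ell\le1$, and for any of our curves $|df(z)|<\kappa_0$ forces $|df|<\kappa_*/2$ on $D_{2\rho}(z)$.
\end{itemize}
Constants $C_0$ may depend on these choices. A \emph{cell} is a square of the $\ell$-grid. A cell $A$ is \emph{flat} if $|df|<\kappa_0$ on $3A$. It is \emph{good} if it contains a point $z$ with $f_z\in\CN_0$, where $\CN_0$ is a small neighborhood of $\CK_0$, to be fixed in Lemma \ref{lem:good}. If $A$ is good, no cell of $5A$ is flat.

\begin{lem}\label{lem:sample}
For $0<\tau<1$, each unit square $U$ contains a set $W_\tau(U)$ of at most $C\tau^{-4}$ points such that
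$$
\sup_U|\xi|\le\tau\Big(\sup_{3U}|\xi|+\|D\xi\|_{L^4(3U)}\Big)+\max_{W_\tau(U)}|\xi| .
$$
A flat cell $A$ contains a set $W(A)$ of at most $C$ points such that
$$
\sup_A|\xi|\le\tfrac14\sup_{3A}|\xi|+\ell\sup_{3A}|D\xi|+\max_{W(A)}|\xi| .
$$
\end{lem}

\begin{proof}
The first claim follows from the interior $W^{1,4}$ estimate and $W^{1,4}\subset C^{1/2}$. For the second, apply the first to $f(\ell\,\cdot)$.
\end{proof}

Let $\CT\to M$ be the bundle whose sections form $T_{J_0}\CJ_\omega$. In the next lemma the norms are $L^2$ norms.

\begin{lem}\label{lem:dual}
\emph{(1)} Suppose $|df|\ge\kappa_0$ somewhere in the cell $A$. Then the interior of $A$ contains a closed disc $\Delta_A$ of radius $1/C_0$ on which $f$ is an embedding with $|df|\ge\kappa_0/2$. There are at most $C_0$ sections $Z_\alpha$, taken from a fixed bounded subset of a fixed finite dimensional space of smooth sections of $\CT$, such that the $\phi_\alpha=1_{\Delta_A}Z_\alpha(f)\del_yf$ are orthonormal and, for all $\zeta$,
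$$
\|\zeta\|^2_{3A}\le\tfrac1{100}\|\zeta\|^2_{5A}+C_0\Big(\|D^*\zeta\|^2_{5A}+\sum_\alpha\langle\zeta,\phi_\alpha\rangle^2\Big).
$$

\emph{(2)} For any cell, the same inequality holds with $A,3A$ in place of $3A,5A$, and with at most $C\ell^2$ orthonormal sections supported in $A$ in place of the $\phi_\alpha$. For a flat cell $C$ sections suffice.
\end{lem}

\begin{proof}
(1) The disc exists by the $C^2$ bound on $f$. Take a dense sequence $Z_1,Z_2,\dots$ of smooth sections of $\CT$. Suppose that for every $j$ the inequality, with the constants $1/200$ and $j$ and the sections $Z_1,\dots,Z_j$, fails for some $J_j\to J_0$, $f_j$ and $\zeta_j$. Normalize $\|\zeta_j\|_{3A}=1$. A subsequence converges to a nonzero solution of $D^*\zeta=0$ along a curve $f\in\CB(J_0)$, with $\int_{\Delta_A}\langle\zeta,Z(f)\del_yf\rangle=0$ for all $Z$.

The map $f$ embeds $\Delta_A$, and $Z\mapsto Zv$ is onto for $v\ne0$ \cite[Lemma 3.2.2]{MS}. So $\zeta$ vanishes on $\Delta_A$, which contradicts unique continuation. Thus some $j$ works. Diagonalize the Gram matrix of the resulting $\phi$'s, discard the eigenvalues below $1/(200j)$, and normalize the remaining vectors.

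(2) This follows from the interior $W^{1,2}$ estimate and the Poincar\'e inequality on small subsquares, after rescaling in the flat case. It uses only bounds on the coefficients of $D$.
\end{proof}

A \emph{system of holes} is a union $H$ of open discs of radius $\rho$ whose centers are $\rho$-separated, lie in good cells, and satisfy $|df|<\kappa_0$. If $\CN_0$ is small, each center is within $\rho/10$ of a critical point of the nearby translate of a curve in $\CK_0$. So the centers are in fact $90\rho$ apart, and $|df|\ge\kappa_0$ at distances between $\rho$ and $3\rho$ from each. For a hole $h$, let $\Pi_h$ be the projection of functions on $\del h$ to their negative Fourier modes.

\begin{lem}\label{lem:good}
There are $\tau_0>0$ and a choice of $\CN_0$ such that the following holds for $J$ close to $J_0$. For every good cell $A$ and every system of holes $H$ there is a set $W(A)\subset A\setminus H$ with
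$$
\#W(A)\le\begin{cases}C\eta\ell^2&\text{if }H\supset3A\cap\{|df|<\kappa_0\},\\ C\ell^2&\text{otherwise,}\end{cases}
$$
and with this property. Let $\xi$ be a $C^1$ section on $4A\setminus H$ with $|\xi|\le1$. Suppose that $|D\xi|\le\tau_0$, that $|\xi^\perp|\le\tau_0$ where $|df|\ge\kappa_0$, that $|\Pi_h\pi(\xi)|\le\tau_0$ for all holes meeting $3A$, and that $|\xi|\le\tau_0$ on $W(A)$. Then $|\xi|\le1/2$ on $A\setminus H$.
\end{lem}

\begin{proof}
Otherwise there are $J_j\to J_0$, $f_j$ and $H_j$ for which no set of the stated size works with $\tau_0=1/j$, and $f_j$ converges to a translate $f$ of a curve in $\CK_0$. We may assume that $A$ is centered at $0$, that $H_j\to H$, and that the same one of the two cases occurs for all $j$. Choose a set $W$ of the stated size among the regular points of $f$ in $A\setminus\overline H$, and let $\xi_j$ be counterexamples for $W$.

A subsequence of $\xi_j$ converges, locally uniformly in the interior of $3A\setminus H$, to a solution of $D\xi=0$. Its normal part vanishes on an open set, hence everywhere. By \eqref{eq:tangent}, $\xi=u\,\del_xf$ with $u$ holomorphic away from the critical points.

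Consider the annulus of radii $\rho,3\rho$ around a hole. There $u_j=\pi(\xi_j)$ is bounded and $|\bar\del u_j|\le C_0(|D\xi_j|+|\xi_j^\perp|)\to0$. Subtract the Cauchy transform of $\bar\del u_j$, which tends to zero in $C^{1/2}$. The principal part of the Laurent series of what remains tends to zero uniformly, by the hypothesis on $\Pi_h$. Hence $u$ extends holomorphically over the hole, and the convergence is uniform up to its boundary.

Thus $\xi$ is a holomorphic section on the interior of $3A$ which vanishes on $W$. It suffices to prove $|\xi|\le1/4$ on $A$. The diameters of the holes add up to at most $1$, so some circle $|z|=r$ with $1.4\ell\le r<1.5\ell$ misses them. By \eqref{eq:subh} and the maximum principle,
$$
\log|\xi|\le C\ell^2+\sum_{w\in W}\log|b_w|\quad\text{on }D_r(0),
$$
where $b_w$ are the Blaschke factors. On $A$ this is at most $C\ell^2-c\,\#W$, which settles the second case.

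In the first case $u$ has no poles. We have $\log|u|\le C-\log|df|$ off the holes. On the holes, which have total area at most $1$, we have $\log|u|\le C\ell^2-\log|df|$. The mean value inequality and \eqref{eq:log} give $\log|u|\le C\eta\ell^2$ on $D_\ell(0)$. Hence $\log|u|\le C\eta\ell^2-c\,\#W$ on $A$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}

\emph{Step 1: the random structure.}
Fix a small $\eta$. For each invariant probability measure $\mu$ make the choices of subsection \ref{ss:linear}. Then choose, in this order, a small $\tau\le1/4$, a large multiple $L\ge\ell^2$ of $\ell$, and small $\kappa\le\kappa_0/2$ and $\eta'$. The requirements on them appear in Steps 3 and 5.

Lemma \ref{lem:select} provides $m$, $L^*$ and $\CU$. Cells with $5A\not\subset Q_R$ will be regarded as neither good nor flat. Shrink $\CU$ so that, when $\mu_{f,R}\in\CU$ and $R$ is large, the cells of $Q_R$ that are neither good nor flat have area at most $2\eta R^2$.

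Finitely many of the sets $\CU$ cover the invariant measures. Let $m$ now be the largest of the corresponding integers, and let $R\in[S^{6^m},2S^{6^m}]$ be a common multiple of $\Lambda$ and the numbers $L^*$. From here on $o(1)$ refers to $S\to\infty$. Constants $C_1,c_1$ may depend on all choices except $S$.

Let $Y_0,\dots,Y_{m-1}$ be independent centered Gaussian sections of $\CT$, with Cameron--Martin space a Sobolev space of order so high that they are almost surely $C^k$. Put $s_i=S^{6^i}$ and
$$
J=J_0\exp(-J_0Y),\qquad Y=\sum_ie^{-s_i^4}Y_i .
$$
We work on the event that all $\|Y_i\|_{C^k}\le1$. Its probability is positive and independent of $S$. For large $S$, every $f\in\CB(J)$ has $\mu_{f,R}$ in one of the sets $\CU$ and satisfies the conclusion of Lemma \ref{lem:select} for some $i$.

Fix $\CU$ and $i$, write $s=s_i$, and fix the $Y_j$ with $j\ne i$. Let $X$ be the set of pairs $(Y_i,f)$ belonging to this $\CU$ and $i$. Put
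$$
\e_i=e^{-s^5},\qquad \e=\e_i/s^2,
$$
and note that $s^6\le R\le s^{C_1}$.

\medskip
\emph{Step 2: coarse classes.}
Divide $X$ into classes by recording:
\begin{itemize}
\item the values of $f$, up to $e^{-s^4}$, on a fixed fine lattice in $3Q_R$;
\item the sets $\Omega$ and $E$;
\item the points $z\in Q_R$ of a lattice of mesh $\ll\varrho'$ with $|df(z)|\ge\kappa$, and for each of them the lattice point nearest to a chosen partner.
\end{itemize}
There are at most $\exp(C_1s^4R^2)=\e^{-o(R^2)}$ classes.

For two members of a class, the difference of the curves in local coordinates solves a linear Cauchy--Riemann equation with bounded coefficients and right-hand side $O(e^{-s^4})$. As in Lemma \ref{lem:sample}, if the lattice is fine enough, then
$$
\sup_Ud(f,f')\le\tfrac12\sup_{3U}d(f,f')+Ce^{-s^4}.
$$
By iteration and interpolation, the two curves are $e^{-cs^4}$-close in $C^5$ on a neighborhood of $2Q_R$.

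Fix a class and one of its members, with curve $f_*$ and structure $J_*$. The operator $D$, the projection $\pi$ and the types of cells will refer to $f_*$.

\medskip
\emph{Step 3: independent perturbations.}
Call the $L$-squares of $\Omega\setminus E$ \emph{blocks}. A cell in a block $B$ is \emph{active} if its distance from $\del B$ exceeds $4\sqrt L$ and it contains a point with $|df_*|\ge\kappa_0$. Take the discs $\Delta_A$ and sections $Z_\alpha$ of Lemma \ref{lem:dual}(1) for all active cells. Let $q_B$ be the number of indices $\alpha$ belonging to $B$, and let $q=\sum q_B\le C_0R^2$.

Put $r=e^{-s^3}$, and let $F$ be the set of points in blocks with $|df_*|\ge\kappa$. We claim that for each active $A$
\begin{equation}\label{eq:tube}
\operatorname{area}\{z\in F\setminus\Delta_A:\dist(f_*(z),f_*(\Delta_A))\le r\}\le R^{-3}.
\end{equation}
For such a $z$ choose $z'\in\Delta_A$ with $d(f_*(z),f_*(z'))\le r$. If $|z-z'|<\varrho$, then $|z-z'|\le C_1r$, and these points have area $O(r)$. Suppose the remaining points have area at least $R^{-3}/2$. Then for one pair $z,z'$ the hypothesis of Lemma \ref{lem:prop} holds with $s^3$ in place of $s$ and $\alpha=c_1R^{-5}$. This gives $\sep(z,z')\le C_1\exp(-c_1s^3/\log R)$, contrary to Lemma \ref{lem:select}(b). So \eqref{eq:tube} holds.

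Let $\chi_A:M\to[0,1]$ be a smooth cut-off at scale $r$, equal to $1$ on $f_*(\Delta_A)$ and supported in its $r$-neighborhood. Fix a smooth function $\vartheta$ with bounded derivatives such that $\vartheta=1$ on $[0,1]$ and $\vartheta(x)\ge\max(1,x/2)$. For $\alpha$ belonging to $A$ set
$$
\widehat Z_\alpha=\chi_AZ_\alpha\Big/\vartheta\Big(\sum_{A'}\chi_{A'}\Big).
$$
Any fixed $C^j$ norm of $\widehat Z_\alpha$ is at most $e^{C_1s^3}$. For $\theta\in\R^q$ write $\widehat Z_\theta=\sum\theta_\alpha\widehat Z_\alpha$ and $|\theta|=\max|\theta_\alpha|$. Then $|\widehat Z_\theta|\le C_0|\theta|$ on $M$.

By \eqref{eq:tube}, we have $\chi_A(f_*)=1_{\Delta_A}$ for all $A$ on $F$, outside a set of area at most $1/R$. Off $F$ we have $|df_*|<\kappa$ in the blocks. Hence for every unit square $U$ in a block
\begin{equation}\label{eq:forcing}
\Big\|\widehat Z_\theta(f_*)\del_yf_*-\sum\theta_\alpha\phi_\alpha\Big\|_{L^4(U)}\le(C_0\kappa+o(1))|\theta| .
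\end{equation}
For small $\kappa$ this implies $|\theta|\le C_0\sup|\widehat Z_\theta|$. In particular the $\widehat Z_\alpha$ are linearly independent.

Projecting orthogonally to their span in the Cameron--Martin space, write
$$
Y_i=Y^\perp+e^{s^4}\widehat Z_t,\qquad t\in\R^q .
$$
Then $t$ is independent of $Y^\perp$. By Hadamard's inequality its density is at most $e^{2s^4q}$.

\medskip
\emph{Step 4: reparametrization.}
Let $G$ be the union of the cells $A$ for which all nine cells of $3A$ are good and not contained in $\Omega$. Let $H$ be the system of holes centered at a maximal $\rho$-separated subset of $G\cap\{|df_*|<\kappa_0\}$.

For each member $f$ of the class we construct a holomorphic function $v$ on $\C\setminus\overline H$, of class $C^{1,1/2}$ up to the boundary and of norm at most $e^{-cs^4}$, such that
$$
\widetilde f(z):=f(z+v(z))=\exp_{f_*(z)}a_f(z)
$$
satisfies
\begin{equation}\label{eq:gauge}
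\Pi_h\pi(a_f)=0\quad\text{for every hole }h.
\end{equation}
Write $v=\sum v_h$, with $v_h$ holomorphic outside $h$ and zero at infinity, so that $\Pi_hv=v_h$. Then \eqref{eq:gauge} reads
$$
v_h=-\Pi_h\big[\Gamma(z,v(z))\big],\qquad
\Gamma(z,w)=\pi\big(\exp_{f_*(z)}^{-1}f(z+w)\big)-w .
$$
Up to a term of $C^4$ norm $e^{-cs^4}$, the function $\Gamma$ vanishes to second order at $w=0$. There are at most $C_0R^2$ holes, and $\Pi_h$ is bounded on $C^{1,1/2}$. The contraction principle therefore gives $v$. The map $\widetilde f$ is $J$-holomorphic, and $\|a_f\|_{C^1}\le e^{-cs^4}$ on $2Q_R\setminus H$.

Now take two members $(t,f)$ and $(t',f')$ of the class with the same $Y^\perp$. Put $\theta=t'-t$, and note that $|\theta|\le C_0e^{-s^4}$. In exponential coordinates the equation for $a=a_f$ has the form
$$
\nabla_xa+\widetilde J(z,a)\nabla_ya+b(z,a)=0 .
$$
The endomorphism $\Psi=\frac12(1-J_*\widetilde J(z,a_f))$ intertwines $\widetilde J(z,a_f)$ with $J_*$, and $\|\Psi-1\|_{C^1}\le e^{-cs^4}$. Subtracting the two equations and setting $\xi=\Psi(a_{f'}-a_f)$, we obtain pointwise on $2Q_R\setminus H$
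\begin{equation}\label{eq:diff}
\big|D\xi+\widehat Z_\theta(f_*)\del_yf_*\big|\le o(1)\,(|\xi|+|\theta|).
\end{equation}
No derivative of $\xi$ appears on the right, because the difference of the two $\widetilde J$'s multiplies $\nabla_ya_{f'}=o(1)$. Evaluating $\widehat Z_\theta$ on $f_*$ instead of the nearby curve costs only $e^{C_1s^3-cs^4}|\theta|$.

\medskip
\emph{Step 5: few numbers determine the curve.}
For a block $B$, extend $f_*^*TM|_B$ and $D$ to a flat square torus of side $L+2\ell$, keeping the curvature and the term of order zero bounded. To do so, choose a unitary frame near $\del B$ with bounded connection form, and cut this form off outside $B$. The resulting bundle has degree $\int_Bf_*^*\sigma+O(\ell L)$.

To each cell of the torus that lies in no $3A$ with $A$ active, attach the sections $\psi_\nu$ of Lemma \ref{lem:dual}(2). Apart from a set of area $CL^{3/2}$ these cells are flat. So there are at most $CL^2/\ell^2+CL^{3/2}$ such sections. Consider
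$$
\CD_B(\xi,\theta_B,\beta)=D\xi+\sum_{\alpha\in B}\theta_\alpha\phi_\alpha+\sum_\nu\beta_\nu\psi_\nu .
$$
Summing the inequalities of Lemma \ref{lem:dual}, and using $(25+9)/100<1$, we get $\|\zeta\|\le C_0\|\CD_B^*\zeta\|$. So $\CD_B$ is onto, with a right inverse whose $L^2$ norm is at most $C_0$, independently of $L$. By Riemann--Roch and the definition of $\gamma$, for large $L$ and then large $S$,
\begin{equation}\label{eq:ker}
\dim\ker\CD_B\le q_B+(2\gamma(J_0)+C\eta)L^2 .
\end{equation}

Let $\chi_B$ be a cut-off on $B$ with $|d\chi_B|\le1$, equal to $0$ within $\sqrt L$ of $\del B$ and to $1$ beyond $2\sqrt L$. Let $\Omega^+$ be the union of the unit squares meeting $\Omega$. Let $Q^j$ be the square $Q_R$ enlarged by $(j+1)L$ on each side, and put $j_0=\lceil2s^5\rceil$. To a member $(t,f)$ of the class we attach the following \emph{observables}.
\begin{enumerate}
\item For each block, the coordinates of the $L^2$-orthogonal projection of $(\chi_Ba_f,t_B,0)$ to $\ker\CD_B$.
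\item The values of $a_f$ on $W_\tau(U)$ for all unit squares $U\subset\Omega^+$, except those lying in a block at distance more than $3\sqrt L$ from its boundary.
\item The values of $a_f$ on $W(A)$ for the good and the flat cells outside $\Omega$.
\item The values of $a_f$ on $W_{1/4}(U)$ for the unit squares of $Q^{j_0}$ lying neither in $\Omega$ nor in a good or flat cell.
\end{enumerate}

Group (2) has at most $C\tau^{-4}(\eta'+L^{-1/2})R^2$ members, which is at most $\eta R^2$ by the choice of $L$ and $\eta'$. In group (3), a good cell falls under the second case of Lemma \ref{lem:good} only if $5A$ meets $\Omega$ or contains a cell that is neither good nor flat. Such cells have area at most $C(\eta+\ell/L)R^2$. Group (4) has at most $C\eta R^2$ members, because $Lj_0=o(R)$. With \eqref{eq:ker}, the total number of observables is at most
\begin{equation}\label{eq:number}
q+(2\gamma(J_0)+C\eta)R^2 .
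\end{equation}

Suppose that the observables of the two members in Step 4 differ by at most $\e$. We claim that
\begin{equation}\label{eq:claim}
N_0\le s\e,\qquad\text{where }N_j=\max\Big(|\theta|,\sup_{Q^j\setminus H}|\xi|\Big).
\end{equation}
The $N_j$ increase with $j$, and $N_{j_0}\le1$. So it suffices to show that $N_j\le N/2$ whenever $j<j_0$ and $N:=N_{j+1}>s\e$. In that case all differences of observables are $o(N)$.

\emph{On $\Omega^+$.}
By \eqref{eq:forcing} and \eqref{eq:diff}, $D\xi$ has $L^4$ norm at most $(C_0\kappa+o(1))N$ on each unit square of a block within $4\sqrt L$ of its boundary. Iterating Lemma \ref{lem:sample} gives $|\xi|\le\delta N$ on the support of $d\chi_B$, where
$$
\delta=C_0\big(2^{-\sqrt L/2}+\kappa\big)+o(1).
$$
Hence $\|\CD_B(\chi_B\xi,\theta_B,0)\|\le C_0L\delta N$. The projection of this vector to the kernel is $o(N)$, and so
$$
\|\chi_B\xi\|_{L^2}+|\theta_B|\le C_0L\delta N .
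$$
We can make $L\delta$ as small as we like by choosing $L$ and then $\kappa$. Moreover $|D\xi|\le C_0N$, so $\xi$ is bounded by $C_0N$ in $C^{1/2}$ on $B$. We may therefore assume that $|\theta|\le\tau N$, and that $|\xi|\le\tau N$ where $\chi_B=1$. On the rest of $\Omega^+$ we use Lemma \ref{lem:sample} and group (2). Altogether,
\begin{equation}\label{eq:omega}
\sup_{\Omega^+}|\xi|\le C_0\tau N,\qquad
\sup_{Q^{j+1}\setminus H}|D\xi|\le C_0\tau N .
\end{equation}

\emph{On the good cells outside $\Omega$.}
Let $w\notin H$ lie in $4A$ for such a cell, with $|df_*(w)|\ge\kappa_0$. Let $z$ be the nearest lattice point of Step 2. Its partners for $f$ and for $f'$ were recorded by the same lattice point and have nearly the same image under $f_*$. So they are $o(1)$ apart.

The point $\widetilde f'(w)$ lies well inside $P_{f'}(z)$. It is therefore within $2e^{-s^6}$ of a point $\widetilde f'(w')$ of the partner plaque, with $w'\in\Omega^+$. This point is within $C|\xi(w')|$ of $\widetilde f(w')$. The latter lies on the partner plaque for $f$, hence within $2e^{-s^6}$ of $P_f(z)$. Finally $\widetilde f(w)\in P_f(z)$, and the tangent plane there is $o(1)$-close to that of $f_*$ at $w$. With \eqref{eq:omega} we conclude that
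$$
|\xi^\perp(w)|\le C_0\tau N .
$$

By \eqref{eq:gauge}, $\Pi_h\pi(\xi)=\Pi_hg$ with $g=\pi((\Psi-1)(a_{f'}-a_f))$. Splitting the kernel of $\Pi_h$ at distance $\e$ gives
$$
|\Pi_hg|\le C_0\big(\log(1/\e)\sup|g|+\e\|g\|_{C^1}\big)=o(N).
$$
If $\tau$ was chosen with $C_0\tau<\tau_0$, Lemma \ref{lem:good} now gives $|\xi|\le N/2$ on $A\setminus H$.

\emph{Elsewhere.}
The triples of the flat cells and of the unit squares in group (4) miss $H$. For small $\tau$, Lemma \ref{lem:sample} and \eqref{eq:omega} give $|\xi|\le N/2$ there. This proves \eqref{eq:claim}.

A point with $|df|\ge\kappa_*$ is at distance at least $\rho$ from $H$, so it lies in the image of $z\mapsto z+v(z)$. Thus \eqref{eq:claim} shows that $f$ and $f'$ are $\e_i$-close and that $|t-t'|\le s\e$.

\medskip
\emph{Step 6: the first moment.}
For fixed $Y^\perp$, each observable ranges over an interval of length at most $1$. By \eqref{eq:number} and \eqref{eq:claim}, the members of the class with this $Y^\perp$ fall into at most $(2/\e)^{q+(2\gamma(J_0)+C\eta)R^2}$ groups. Within a group all curves are $\e_i$-close, and $t$ lies in a cube of side $2s\e$. The expected number of these cubes that contain the random vector $t$ is at most
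$$
(2/\e)^{q+(2\gamma(J_0)+C\eta)R^2}\big(2s\e\,e^{2s^4}\big)^q
=\e_i^{-(2\gamma(J_0)+C\eta+o(1))R^2}.
$$
Summing over the classes changes only the term $o(1)$.

Let $\nu$ be the largest number of curves $f$ with $(Y_i,f)\in X$ no two of which are $\e_i$-close. Its superlevel sets are analytic, so it is a measurable function of $(Y_0,\dots,Y_{m-1})$. The last expression bounds its expectation. The constant $C$ does not depend on $\mu$, so we may choose $\eta$ at the outset with $2\gamma(J_0)+C\eta<a$. By Markov's inequality, the probability that $\nu>\e_i^{-aR^2}$ tends to zero.

There are finitely many pairs $(\CU,i)$. So for large $S$ some outcome with all $\|Y_j\|_{C^k}\le1$ satisfies all these bounds. For each pair take a maximal family of curves no two of which are $\e_i$-close. These are the sets required in Theorem \ref{thm:count}. \qed

\section{Proof of Lemma \ref{lem:select}}\label{sec:select}

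Let $m=\lceil C/\eta'\rceil$ with $C$ a large absolute constant. Choose integers $L=L_0,L_1,\dots,L_m=L^*$, each dividing the next, with $L_{i+1}\ge CL_i/\eta'$. By Lemma \ref{lem:typical}(2) there is a compact set $\CK$ of constant and primitive curves with $\mu(\CK)>1-\eta'/4$.

Given an open neighborhood $\CN$ of $\CK$, call an $L$-square \emph{typical} if it contains a point $z$ with $f_z\in\CN$. We take $\CU=\{\nu:\nu(\CN)>1-\eta'/4\}$, where $\CN$ is given by the next lemma.

\begin{lem}\label{lem:remove}
If $\CN$ is small, $J$ is close to $J_0$ and $s$ is large, the following holds for all $i<m$. Let $z,z'$ lie in typical squares, with $|z-z'|\ge\varrho$, $|df|\ge\kappa/2$ at both, and $\sep(z,z')\le e^{-s^2}$. Then within distance $100L_i$ of $\{z,z'\}$ there are a square $B$ of the $L_i$-grid and a set $B'$ disjoint from it with this property: every $w\in B$ with $|df(w)|\ge3\kappa/4$ has a point $w'\in B'$ with
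$$
\sep(w,w')\le e^{-s},\qquad|df(w')|\ge|df(w)|-\kappa/(8m).
$$
\end{lem}

\begin{proof}
Take a sequence of counterexamples along which $\CN$ shrinks to $\CK$, $J\to J_0$ and $s\to\infty$. We may assume that $f_z\to u$ and $f_{z'}\to v$. Both limits are primitive, and their plaques at $0$ coincide. By Lemma \ref{lem:typical}(1), $u(w)=v(\lambda w)$ for some $\lambda\ne0$. After exchanging $z$ and $z'$ if necessary, $|\lambda|\le1$.

The regular points of $u$ form a connected set. Apply Lemma \ref{lem:prop} along chains of overlapping plaques in a compact connected part of it, with a smaller threshold in place of $\kappa$ where needed. We find that every $w$ at bounded distance from $z$ with $|df(w)|\ge0.6\kappa$ has a point
\begin{equation}\label{eq:copy}
w'=z'+\lambda(w-z)+o(1)
\end{equation}
with $\sep(w,w')\le e^{-c's^2}$. Here $c'>0$ is independent of the term of the sequence. Since $|\lambda|\le1$, we also have $|df(w')|\ge|df(w)|-o(1)$.

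If $|z-z'|\ge5L_i$, let $B$ be the grid square containing $z$, and let $B'$ be a small neighborhood of its image under \eqref{eq:copy}.

Otherwise we may assume $z'-z\to b\ne0$. Then $u\circ\Phi=u$ for $\Phi(w)=b+\lambda w$. As $u$ is not constant, $|\lambda|=1$. So $\Phi$ is a nontrivial translation or rotation. Choose $w_0$ with $|w_0|\le10L_i$, at distance at least $10L_i$ from the center if there is one. The orbit of $w_0$ moves in steps of length at most $25L_i$ and leaves $D_{5L_i}(w_0)$. Hence
$$
5L_i\le|\Phi^p(w_0)-w_0|\le30L_i
$$
for some $p$. Let $B$ be the grid square containing $z+w_0$, and apply \eqref{eq:copy} $p$ times.

In both cases the conclusion holds far out in the sequence, a contradiction.
\end{proof}

We now construct decreasing sets $\Omega_i$, each a union of $L_i$-squares, starting from $\Omega_m=Q_R$. Suppose $\Omega_{i+1}$ is given, and let $s=S^{6^i}$. Let $E'$ be the union of the $L$-squares that are not typical or come within $200L_i$ of a line of the $L_{i+1}$-grid. Its area in $Q_R$ is at most $\eta'R^2/2$.

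Among the pairs in $\Omega_{i+1}\setminus E'$ that violate (b), choose a maximal family in which distinct pairs are at least $300L_i$ apart. Let $E''$ be the union of the $L$-squares that come within $300L_i$ of a chosen pair.

If $E''$ has area at most $\eta'R^2/2$, we stop and put $\Omega=\Omega_{i+1}$ and $E=\Omega\cap(E'\cup E'')$. Then (b) holds by maximality.

Otherwise there are at least $c\eta'R^2/L_i^2$ chosen pairs. For each of them remove from $\Omega_{i+1}$ the square $B$ of Lemma \ref{lem:remove}, and call the result $\Omega_i$. All the sets $B'$ remain in $\Omega_i$, and the area has dropped by at least $c\eta'R^2$.

By the choice of $m$, the process stops at some $i\ge0$. To prove (a), follow a point with $|df|\ge\kappa$ through the completed steps, replacing $w$ by $w'$ whenever it is removed. In total $|df|$ decreases by at most $\kappa/8$. The separations add up to at most $\sum_{j>i}\exp(-S^{6^j})\le2e^{-s^6}$. \qed

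\section{Generic width estimate}\label{sec:width}

For $\e_0,a>0$ let
$$
\mathcal W(\e_0,a)=\{J:\Widim_{\e_0}(\CB(J),d_R)<aR^2\text{ for some }R\in\N\}.
$$
This set is $C^k$-open. Indeed, a cover of $\CB(J)$ can be shrunk to a closed cover and then thickened in $\CL$ without increasing its multiplicity, and the thickened family covers $\CB(J')$ for $J'$ near $J$.

\begin{thm}\label{thm:dense}
If $J_0\in\CJ_\omega$ has no nonconstant sphere and $a>2\gamma(J_0)$, then $J_0$ lies in the $C^\infty$-closure of $\mathcal W(\e_0,a)\cap\CJ_\omega$ for every $\e_0>0$.
\end{thm}

\begin{proof}
We may assume that $\e_0$ is small. Fix $2\gamma(J_0)<a_1<a_2<a$, a small $\eta>0$ and an integer $\Lambda\ge1/\eta$. Theorem \ref{thm:count} controls only images. So we first construct coordinates on the space of curves that depend on little more than the image.

Let $g$ be primitive. Choose a closed disc $\Delta\subset Q_\Lambda$ on which $g$ is an embedding, and put
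$$
h_g(f)=\max_{w\in\frac14\Delta}\dist(g(w),f(\Delta))+d(f(0),g(0))+d(f(1),g(1)).
$$
Then $g$ is an isolated zero of $h_g$ in $\CB(J_0)$. Indeed, by Lemma \ref{lem:typical}(1) a nearby zero has the form $g\circ\phi$, with $\phi$ affine and close to the identity. The fibers of $g$ are discrete, so $\phi$ fixes $0$ and $1$.

Choose an open neighborhood $N_g\subset\CL$ of $g$, of $d_\Lambda$-diameter less than $\e_0/3$, whose closure contains no other such zero. Take it so small that, for $f\in N_g\cap\CB(J)$, the derivative $|df|$ is bounded below on $\Delta$ by some $\kappa_g>0$, and the distances in the first term of $h_g$ are attained in $\frac12\Delta$. On $\del N_g\cap\CB(J_0)$ we have $h_g\ge2\delta_g$ for some $\delta_g>0$. Hence
$$
\chi_g=1_{N_g}\cdot(\delta_g-h_g)_+
$$
is continuous on a compact neighborhood of $\CB(J_0)$, with support inside $N_g$.

For the constant curves put
$$
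N_0=\{f:\diam f(Q_\Lambda)<\e_0/3\},\qquad h_0(f)=\diam f(W_\del),
$$
where $W_\del\ni0,1$ is a $c\e_0$-dense subset of $\del Q_\Lambda$ with at most $C\Lambda/\e_0$ points. In small coordinate balls the squared norm is $J_0$-plurisubharmonic. So $\diam f(Q_\Lambda)\le C\diam f(\del Q_\Lambda)$ on $\overline N_0\cap\CB(J_0)$. If $c$ is small, $h_0$ is therefore positive on $\del N_0\cap\CB(J_0)$, and we define $\chi_0$ by the same formula.

By averaging over a period, Lemma \ref{lem:typical}(2) also holds for $\Lambda\Z^2$-invariant measures. These form a compact set. So there are finitely many of the above functions $\chi_0,\dots,\chi_p$ and $\delta>0$ such that $\chi=\max\chi_j$ exceeds $2\delta$ with probability greater than $1-\eta$ for each such measure. Consequently, if $J$ is close to $J_0$ and $R$ is large, every $f\in\CB(J)$ satisfies $\chi(f_z)>2\delta$ at all but a fraction $2\eta$ of the \emph{sites} $z\in\Lambda\Z^2\cap[0,R)^2$.

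Embed $M$ in a Euclidean space. Let $W$ be an $\e_0/10$-dense subset of $Q_\Lambda$ with at most $C\Lambda^2/\e_0^2$ points, and set
$$
F(f)=\Big(\chi_0(f),\dots,\chi_p(f),\ f(0),\ (\delta-\chi(f))_+\,f|_W\Big).
$$
There is $\delta'>0$ such that $|F(f)-F(f')|_\infty\le2\delta'$ implies $d_\Lambda(f,f')\le0.9\e_0$. Indeed, if $\chi(f)\ge\delta/2$, both curves lie in the same $N_j$ and have nearly the same value at $0$. Otherwise their values on $W$ are close.

Apply Theorem \ref{thm:count} with $a_1$, with $\Lambda$, and with $\kappa_*$ the least of the finitely many $\kappa_g$. Let
$$
F_R:\CB(J)\to\R^d,\qquad F_R(f)=(F(f_z))_{z\text{ a site}},
$$
so that $d=O(R^2)$. Consider the curves $f$ which are $\e_i$-close to a given $f'\in\CF_i$. If one of them has $\chi_j(f_z)>0$, then for large $S$ all of them have $f_z\in N_j$. When $j\ne0$, the first term of $h_j(f_z)$ is then within $\e_i$ of that for $f'$.

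Thus the values of $f$ on $z+W_\del$, given up to $\e_i$, determine all $\chi_j(f_z)$ up to $O(\e_i)$. The last component of $F(f_z)$ vanishes if $\chi(f'_z)>2\delta$. At the remaining sites we also specify $f$ on $z+W$. In all we specify at most $C\e_0^{-2}\eta R^2$ real numbers. Hence, if $\eta$ was chosen small, $F_R(\CB(J))$ is covered by boundedly many families of cubes, the $i$-th of which has at most $\e_i^{-a_2R^2}$ members of side $O(\e_i)$.

We finish with the argument of Lindenstrauss and Weiss \cite{LW}, in the form with random grids that also appears in \cite{LWW}. Translate the cubical grid of mesh $\delta'$ in $\R^d$ at random, and let $l=\lceil aR^2\rceil$. A given cube of side $O(\e_i)$ meets the skeleton of codimension $l$ with probability at most $2^dO(\e_i)^l$. Since $a>a_2$ and $\e_i\to0$, for large $S$ some translate of this skeleton misses $F_R(\CB(J))$.

In the barycentric subdivision, take the open stars of the barycenters of the faces of codimension less than $l$. They cover the complement of the skeleton with multiplicity at most $l$, and have diameter at most $2\delta'$. Pulling them back by $F_R$ gives
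$$
\Widim_{\e_0}(\CB(J),d_R)\le l-1<aR^2 .
$$
By openness we may replace $J$ by a smooth structure. Since $k$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The boundary in $\CJ_\omega$ of each open set $\mathcal W(\e_0,a)$ is nowhere dense. Let $\CJ_\omega^{md}$ be the complement of the union of these boundaries over rational $\e_0,a$. Suppose $J\in\CJ_\omega^{md}$ has no nonconstant sphere. By Theorem \ref{thm:dense}, $J\in\mathcal W(\e_0,a)$ for all rational $\e_0>0$ and $a>2\gamma(J)$. Hence $\mdim\CB(J)\le2\gamma(J)$.
\end{proof}

\section{Calabi--Yau and negatively monotone manifolds}\label{sec:cor}

\begin{proof}[Proof of Theorem \ref{thm:gromov}]
Taking $\sigma=\lambda\omega$ shows that $\gamma(J)=0$ for every tame $J$. So Theorem \ref{thm:main} gives one implication.

The other holds for all $J$, by Gromov's construction \cite{G2}. Let $u:\C P^1\to M$ be a nonconstant $J$-holomorphic sphere, parametrized to be an immersion at $\infty$. The meromorphic functions
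$$
p_b(z)=\sum_{\nu\in\Z^2}b_\nu(z-\nu)^{-3},\qquad|b_\nu-1|\le\tfrac12,
$$
have uniformly bounded spherical derivative, and the germ of $u\circ p_b$ at $\nu$ determines $b_\nu$. After a dilation of $\C$, the map $b\mapsto u\circ p_b$ embeds the full shift on a closed disc into $\CB(J)$, equivariantly for a lattice. This shift has mean dimension $2$ \cite{LW}, so $\mdim\CB(J)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:zero}]
By \eqref{eq:index}, a generic $J$ has no simple sphere, hence no nonconstant sphere. Now apply Theorem \ref{thm:gromov}. A hypersurface of degree $d$ in $\C P^{n+1}$ has $c_1$ equal to $n+2-d$ times the hyperplane class, so the hypothesis holds when $d\ge2n$.
\end{proof}

\section{Appendix: typical curves for invariant measures}

We prove Lemma \ref{lem:typical}. We use two consequences of the local structure theorem of Micallef and White \cite{MW}, \cite[Appendix E]{MS}. First, every nonconstant germ of a $J_0$-curve is the composition of an injective germ with a holomorphic function. Second, two injective germs through a point either differ by a reparametrization or have representatives that meet only at that point.

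It follows that the injective germs, up to reparametrization, form a Hausdorff complex curve $\mathcal E$ whose charts are the injective discs. It carries a tautological, locally injective $J_0$-holomorphic map to $M$. Every nonconstant entire curve $f$ lifts to a component of $\mathcal E$. The universal cover of this component is not the disc, by Liouville's theorem, and it is not the sphere, by hypothesis. Hence
$$
f=g\circ p,
$$
where $p$ is entire and $g:\C\to M$ is the locally injective map induced on the universal cover. We call $f\in\CB(J_0)$ \emph{primitive} if $p$ is affine and $r^{-2}\int_{D_r(0)}f^*\omega$ has a positive limit.

\medskip
\emph{Proof of (1).}
The curve $f$ lifts to the component which $g$ covers universally. So $\phi$ extends to an entire function with $f=g\circ\phi$. The area of $f$ on $D_r(0)$ is $O(r^2)$, while $g$ has area at least $c_gt^2$ on $\{t\le|w|\le2t\}$ for large $t$. Thus for large $r$, the restriction of $\phi$ to $D_r(0)$ omits a value in each of the annuli with $t=r^{3/2}$ and $t=3r^{3/2}$. By Schottky's theorem, $|\phi|=O(r^{3/2})$ on $D_{r/2}(0)$. So $\phi$ is affine.

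\medskip
\emph{Proof of (2).}
By the ergodic theorem, the area density exists and is positive for almost every nonconstant $f$. Write $f=g\circ p$ as above. The curve $g$ has infinite area, since otherwise it would extend to a sphere by removal of singularities.

Let $\nu$ be the restriction of $g^*\omega$ to a large disc. Let $N_p$ and $T_p$ be the counting function and the characteristic of $p$. Jensen's formula gives
$$
\nu(\C)\,T_p(r)+O(1)=\int N_p(r,w)\,d\nu(w)\le\int_0^r\frac{dt}t\int_{D_t(0)}f^*\omega\le Cr^2 .
$$
Since $\nu(\C)$ can be arbitrarily large, $T_p(r)=o(r^2)$. So $\log\max_{D_r(0)}|p'|\le o(r^2)$, and $p'$ has $o(r^2)$ zeros in $D_r(0)$.

These zeros are exactly the points where $f$ is not locally injective. They have density zero, so by the ergodic theorem almost surely there are none. Then $p'=e^{\alpha z+\beta}$. If $\alpha\ne0$, the translates of $f$ by positive multiples of one of $\pm1,\pm i$ converge to a constant. By Poincar\'e recurrence this happens only on a null set. Hence $p$ is almost surely affine.

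\medskip
\emph{Proof of (3).}
By \eqref{eq:subh}, the functions $\psi_\ell(z)=\ell^{-2}\log|\del_xf(\ell z)|$ satisfy $\Delta\psi_\ell\ge-C$, and they are bounded above. Critical points are isolated, so by invariance $df(0)\ne0$ for almost every nonconstant $f$. By invariance again, for each $\delta>0$ the expected area of $\{|\psi_\ell|>\delta\}\cap D_{20}(0)$, taken over the nonconstant curves, tends to zero. For functions that are uniformly bounded above and satisfy $\Delta\psi\ge-C$, convergence to zero in measure implies convergence in $L^1_{loc}$, by the compactness theorem for subharmonic functions. Hence $\int_{D_{10}(0)}|\psi_\ell|\to0$ in probability, which is the assertion. \qed

\end{document}
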